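\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\SSch}{\mathfrak S}
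\newcommand{\GG}{\mathbf G}
\newcommand{\eps}{\varepsilon}
\newcommand{\tu}{\widetilde u}
\newcommand{\tv}{\widetilde v}
\newcommand{\tw}{\widetilde w}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Hom}{Hom}

\title[Two-sided lifting and positivity]{Two-sided coefficient lifting and positivity\\ for triple Schubert coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 05E14; Secondary 14N15, 14N35, 19E08}

\begin{document}

\begin{abstract}
Hwang proved that the coefficient of $x^\alpha$ in $\partial_{w/v}\SSch_u(x;y)$ is a triple Schubert coefficient for a larger symmetric group. He asked whether the coefficient of $x^\alpha y^\beta$ is, up to sign, a single ordinary Schubert structure constant. We prove that it is, with explicit indices, and that the same indices work in $K$-theory, quantum cohomology, and quantum $K$-theory. We also prove the positivity conjectures of Gao--Xiong and Samuel for triple coefficients in $K$-theory and quantum $K$-theory. In particular, the quantum $K$-theory structure constants of complete flag varieties alternate in sign. In every Lie type, we lift the coefficients of equivariant structure constants to ordinary structure constants of a Kac--Moody group.
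\end{abstract}

\maketitle

\section{Introduction}

The Schubert polynomials $\SSch_w(x)$ represent the Schubert classes of the complete flag variety, and their structure constants $c^w_{u,v}$ count points in intersections of three Schubert varieties. A product of two double Schubert polynomials with independent second alphabets defines the \emph{triple Schubert coefficients}:
\[
\SSch_u(x;y)\SSch_v(x;t)=\sum_w c^w_{u,v}(y,t)\,\SSch_w(x;t).
\]
They are computed by Macdonald's skew divided differences \cite{Sam24}, \cite[Proposition~2.7]{Hw26}:
\begin{equation}\label{eq:skew}
\partial_{w/v}\SSch_u(x;y)=c^w_{u,v}(y,x).
\end{equation}
Kirillov \cite{Kir07} conjectured that $\partial_{w/v}\SSch_u(x)$ has nonnegative coefficients, and Gao and Xiong \cite{GX25} proved this. Hwang \cite[Theorem~1.2]{Hw26} then explained it by a lifting theorem: for $u,v,w\in S_n$, the coefficient of $t^\alpha$ in $c^w_{u,v}(y,t)$ is $c^{\tw}_{\tu,\tv}(y,0)$ for explicit $\tu,\tv,\tw\in S_{n+|\alpha|}$. This is still a polynomial in $y$, which led him to the following question.

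\begin{ques}[{\cite[Question~5.4]{Hw26}}]\label{ques:hwang}
Is $(-1)^{|\beta|}[x^\alpha y^\beta]\,\partial_{w/v}\SSch_u(x;y)$ one ordinary Schubert structure constant, with indices built explicitly from $u,v,w,\alpha,\beta$?
\end{ques}

We answer this affirmatively in a more general setting. Let $P_w(x;y)$ be the quantum double Grothendieck polynomials, with $K$-theory parameter $\eps$ and quantum parameters $q_1,q_2,\dots$. Define $C^{w,d}_{u,v}(y,t)$ by
\begin{equation}\label{eq:triple}
P_u(x;y)P_v(x;t)=\sum_{w,d}q^d\,C^{w,d}_{u,v}(y,t)\,P_w(x;t)
\end{equation}
(see Section~\ref{sec:conv}). The value $\eps=0$ gives quantum cohomology, $\eps=-1$ gives quantum $K$-theory, and $d=0$ gives the classical theories. The constants $C^{w,d}_{u,v}(0,0)$ are the \emph{ordinary} structure constants. We write
\[
a\oplus b=a+b+\eps ab,\qquad \bar a=\frac{-a}{1+\eps a},\qquad a\ominus b=a\oplus\bar b.
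\]

For $0\le m\le n$, $\alpha\in\NN^n$, and $\beta\in\NN^m$, Definition~\ref{def:lift} gives the \emph{two-sided lift} $(\tu,\tv,\tw)$ of $(u,v,w)$ to $S_{n+m+|\alpha|+|\beta|}$. Hwang encodes $\alpha$ by blocks of values whose spare elements go to the end of the one-line notation. We encode $\beta$ by a second family of blocks whose spare elements go to the beginning.

\begin{thm}\label{thm:main}
Let $u,v,w\in S_n$, $d\in\NN^{n-1}$, $0\le m\le n$, $\alpha\in\NN^n$, and $\beta\in\NN^m$. Put $r=|\beta|$, $\widetilde d=(0^r,d,0,\dots,0)$, and $\widetilde y=(0^{m+r},y_{m+1},\dots,y_n,0,\dots,0)$. Then
\begin{equation}\label{eq:main}
[t^\alpha\,\bar y_1^{\beta_1}\cdots\bar y_m^{\beta_m}]\;C^{w,d}_{u,v}(y,t)=C^{\tw,\widetilde d}_{\tu,\tv}(\widetilde y,0).
\end{equation}
For $m=n$, the right side is a single ordinary structure constant.
\end{thm}

For $\eps=0$ and $d=0$, the case $m=0$ is Hwang's theorem, and the case $m=n$ answers Question~\ref{ques:hwang}.

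Theorem~\ref{thm:main} reduces the positivity of monomial coefficients to the positivity of ordinary structure constants. In quantum $K$-theory the latter is itself a conjecture, which goes back to Lenart and Maeno \cite{LM06}; see \cite{BCMP22}, where minuscule flag varieties are treated. Moreover, one expects more than monomial positivity. The following was conjectured by Gao and Xiong \cite{GX25} for $d=0$ and by Samuel \cite[Conjecture~3.23]{Sam26b} in general.

\begin{conj}\label{conj:pos}
Every $C^{w,d}_{u,v}(y,t)$ is a polynomial with nonnegative integer coefficients in $\eps$ and the differences $t_i\ominus y_j$.
\end{conj}

The case $\eps=0$ is due to Gao and Xiong \cite{GX25} for $d=0$ and to Xiao and Yue \cite[Appendix]{Sam26a} for all $d$. For general $\eps$, the conjecture is known for $d=0$ with separated descents \cite{FGX25}, and in the Pieri case \cite{Sam26b}. We prove all of it, in a sharper form.

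\begin{thm}\label{thm:pos}
Let $u,v,w\in S_n$, $\kappa=\ell(u)+\ell(v)-\ell(w)-2|d|$, and $z_{ij}=t_i\ominus y_j$. Then $C^{w,d}_{u,v}(y,t)$ is a finite sum of terms
\begin{equation}\label{eq:terms}
\eps^{|I|-\kappa}\prod_{(i,j)\in I}z_{ij}\prod_{i,j\le n}(1+\eps z_{ij})^{m_{ij}},
\qquad I\subseteq[n]^2,\quad |I|\ge\kappa,\quad m_{ij}\in\NN.
\end{equation}
The equivariant structure constant $C^{w,d}_{u,v}(t,t)$ has such an expansion in which only the $t_i\ominus t_j$ with $i>j$ occur.
\end{thm}

The method of Theorem~\ref{thm:main} also applies in other Lie types. Let $G$ be a semisimple or symmetrizable Kac--Moody group with simple roots $\gamma_i$. Let $p^w_{u,v}$ be the structure constants of the equivariant cohomology or $K$-theory of $G/B$, in the basis given by the opposite Schubert varieties or their structure sheaves. Put $\theta_i=\gamma_i$ in cohomology and $\theta_i=1-e^{-\gamma_i}$ in $K$-theory. Given integers $a_i\ge0$, attach to each node $i$ of the Dynkin diagram a path of new nodes $(i,1),\dots,(i,a_i)$, using simple bonds. Let $G_a$ be the resulting group, and put $z_a=\prod_i s_{i,a_i}\cdots s_{i,1}$.

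\begin{thm}\label{thm:km}
The coefficient of $\prod_i\theta_i^{a_i}$ in $p^w_{u,v}$ is the non-equivariant structure constant of $G_a$ with lower indices $u,v$ and upper index $z_aw$.
\end{thm}

These are the coefficients whose signs are determined in \cite{Gra01,AGM11,BK17}. We do not know whether $G_a$ can be replaced by a group of type $A$ when $G$ has type $A$. Nor do we identify the multiplicities of the terms \eqref{eq:terms} with structure constants.

Section~\ref{sec:conv} fixes the conventions. Section~\ref{sec:extract} shows how the left action of the symmetric group extracts a coefficient, and Section~\ref{sec:lift} constructs the lift. Theorems~\ref{thm:main} and~\ref{thm:km} are proved in Section~\ref{sec:main}. Section~\ref{sec:direct} contains a positivity theorem for equivariant direct images, which Section~\ref{sec:laumon} applies to Laumon spaces to prove Theorem~\ref{thm:pos}.

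\section{Conventions and the coefficients in the statements}\label{sec:conv}

This section records known facts in the form we need.

\subsection{Permutations}
We put $[n]=\{1,\dots,n\}$ and use one-line notation. The permutation $s_i\sigma$ arises from $\sigma$ by exchanging the values $i$ and $i+1$, and $s_i\sigma>\sigma$ exactly when $i$ precedes $i+1$ in $\sigma$. As in \cite{Hw26}, $\langle m_1,\dots,m_k\rangle\in S_N$ begins with $m_1,\dots,m_k$ and lists the other values in increasing order.

\subsection{Quantum double Grothendieck polynomials}
Let $\Lambda$ be the ring generated over $\ZZ[\eps]$ by $a$ and $\bar a$, where $a$ runs over the letters of the coefficient alphabets $y$, $t$, and later $Y$. It is a domain. Coefficients of monomials refer to power series expansions of its elements.

Put $D_{-1}=0$, $D_0=1$, and
\begin{equation}\label{eq:D}
D_k(b)=(x_k\oplus b)\,D_{k-1}(b)+q_{k-1}\bigl(1+\eps(x_k\oplus b)\bigr)D_{k-2}(b).
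\end{equation}
By induction, $D_k(b)=\sum_{l=0}^k b^{k-l}(1+\eps b)^l\,\hat e^{\,k}_l$ with $\hat e^{\,k}_l\in\ZZ[\eps,x,q]$. Here $\hat e^{\,k}_0=1$, and $\hat e^{\,k}_l$ becomes $e_l(x_1,\dots,x_k)$ at $q=0$. The \emph{standard products} $\prod_k e_{l_k}(x_1,\dots,x_k)$ form a basis of $\ZZ[x]$ \cite{FGP97}.

Let $\mathfrak G_w(x;y)$ be the double Grothendieck polynomials \cite{FK94}, normalized by $\mathfrak G_{w_0}=\prod_{i+j\le n}(x_i\ominus y_j)$. We obtain $P_w(x;y)$ by expanding $\mathfrak G_w(x;y)$ in standard products and replacing each of them by $\prod_k\hat e^{\,k}_{l_k}$. This operation is $\Lambda$-linear, so the standard properties of $\mathfrak G_w$ give the following.

\begin{enumerate}
\item[(P1)] $P_w$ is unchanged under $S_n\subset S_{n+1}$. It is homogeneous of degree $\ell(w)$, where the letters have degree $1$, $\deg\eps=-1$, and $\deg q_i=2$.
\item[(P2)] For the longest element of $S_n$, we have $P_{w_0}(x;y)=\prod_{k=1}^{n-1}D_k(\bar y_{n-k})$.
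\item[(P3)] If $s_i$ exchanges $y_i$ and $y_{i+1}$, and $\theta=y_i\ominus y_{i+1}$, then
\[
s_iP_w=\begin{cases}P_w&\text{if }s_iw>w,\\ (1+\eps\theta)P_w+\theta P_{s_iw}&\text{if }s_iw<w.\end{cases}
\]
\end{enumerate}

\subsection{Triple coefficients}
Let $H_n(t)$ be the quotient of $\Lambda[x_1,\dots,x_n][[q_1,\dots,q_{n-1}]]$ by the elements $f_l=\hat e^{\,n}_l-e_l(t_1,\dots,t_n)$ for $l\in[n]$. These relations say that $D_n(b)=\prod_{i\le n}(t_i\oplus b)$.

\begin{lem}\label{lem:basis}
The $P_w(x;t)$ with $w\in S_n$ form a basis of $H_n(t)$ over $\Lambda[[q]]$.
\end{lem}

\begin{proof}
The $\mathfrak G_w(x;t)$ form a basis of $\Lambda[x_1,\dots,x_n]$ over the symmetric polynomials. Hence the products $f_1^{k_1}\cdots f_n^{k_n}P_w$ reduce at $q=0$ to a $\Lambda$-basis, and they form a $q$-adic topological basis of the power series ring. The ideal is the closed span of those with some $k_l>0$.
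\end{proof}

For $u,v\in S_n$, we read \eqref{eq:triple} in $H_n(t)$. This defines $C^{w,d}_{u,v}(y,t)\in\Lambda$, homogeneous of degree $\kappa$. It does not depend on $n$, and it agrees with the coefficient in the expansion over $S_\infty$; this follows from Lemma~\ref{lem:delete}(ii) with $k=N$.

\begin{rmk}\label{rmk:QK}
For $\eps=0$, the ring $H_n(t)$ is the equivariant quantum cohomology of the flag variety $\mathrm{Fl}_n$, with Schubert classes $P_w$ \cite{LS14}. For $\eps=-1$, put $X_j=1-x_j$ and $q_0=q_n=0$. Then \eqref{eq:D} gives
\[
D_k(b)=\sum_{J\subseteq[k]}(b-1)^{|J|}\prod_{j\in J}X_j\prod_{j\in J,\ j-1\notin J}(1-q_{j-1}).
\]
The invertible substitution $X_j\mapsto X_j(1-q_j)/(1-q_{j-1})$ turns the $P_w$ into the polynomials of Lenart and Maeno \cite{LM06}. It turns $H_n(t)$ into the presentation of equivariant quantum $K$-theory in which, by \cite[Theorem~2]{MNS23}, these polynomials represent the Schubert structure sheaves.
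\end{rmk}

\section{Extracting a coefficient with the left action}\label{sec:extract}

Let $Y=(Y_1,\dots,Y_N)$. Permutations of $Y$ act on $H_N(Y)$ by ring automorphisms. For $F\in H_N(Y)$, let $F_\sigma$ be the coefficient of $P_\sigma(x;Y)$ in $F$. For $g\in\Lambda[[q]]$, put
\[
\delta_ig=\frac{s_ig-g}{Y_{i+1}\ominus Y_i}.
\]
The next lemma is a standard use of the left action; see \cite{Knu03,MiNS20}.

\begin{lem}\label{lem:left}
If $s_iF=F$ and $s_i\sigma>\sigma$, then $F_{s_i\sigma}=\delta_iF_\sigma$.
\end{lem}

\begin{proof}
By (P3), comparing coefficients of $P_\sigma$ in $F=s_iF$ gives $F_\sigma=s_iF_\sigma+(Y_i\ominus Y_{i+1})\,s_iF_{s_i\sigma}$. Apply $s_i$ to this identity.
\end{proof}

\begin{lem}\label{lem:chain}
Let $g\in\Lambda[[q]]$, and let $|_0$ denote evaluation at $Y_p=\dots=Y_{p+k}=0$.
\begin{enumerate}
\item[(i)] If $g$ does not involve $Y_{p+1},\dots,Y_{p+k}$, then $(\delta_{p+k-1}\cdots\delta_pg)|_0=[Y_p^k]\,g$.
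\item[(ii)] If $g$ does not involve $Y_p,\dots,Y_{p+k-1}$, then $(\delta_p\cdots\delta_{p+k-1}g)|_0=[\bar Y_{p+k}^{\,k}]\,g$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\delta_i=(1+\eps Y_i)\partial_i$, where $\partial_i$ is the usual divided difference in $Y$. The factor $1+\eps Y_i$ commutes with $\partial_{i'}$ for $i'>i$. By the classical formula for iterated divided differences \cite[Lemma~3.1]{Hw26},
\[
\delta_{p+k-1}\cdots\delta_p(Y_p^j)=h_{j-k}(Y_p,\dots,Y_{p+k})\prod_{i=p}^{p+k-1}(1+\eps Y_i).
\]
At zero this is $1$ for $j=k$ and $0$ otherwise, which proves (i). Since $Y_{i+1}\ominus Y_i=\bar Y_i\ominus\bar Y_{i+1}$, part (ii) is part (i) for the alphabet $\bar Y_{p+k},\dots,\bar Y_p$.
\end{proof}

\section{Lifting the triple coefficient}\label{sec:lift}

\subsection{Deleting the first or the last entry}
Let $Y^{(k)}$ be $Y$ with $Y_k$ omitted. If $q_1=0$, then $D_j(b)$ is $x_1\oplus b$ times the polynomial $D_{j-1}(b)$ in $x_2,x_3,\dots$ and $q_2,q_3,\dots$. Hence the substitution $\phi_k\colon x_1\mapsto Y_k$ induces a ring homomorphism from $H_N(Y)/(q_1)$ to $H_{N-1}(Y^{(k)})$, written in the shifted variables. If $q_{N-1}=0$, then $D_N(b)=(x_N\oplus b)D_{N-1}(b)$, and $\psi_k\colon x_N\mapsto Y_k$ induces a homomorphism from $H_N(Y)/(q_{N-1})$ to $H_{N-1}(Y^{(k)})$. For $q=0$ these are instances of the pattern maps used in \cite{BS98,LRS06}.

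\begin{lem}\label{lem:delete}
Let $\sigma\in S_N$. Let $\sigma'\in S_{N-1}$ be the pattern that remains after deleting the first entry of $\sigma$ in \textup{(i)}, and the last entry in \textup{(ii)}.
\begin{enumerate}
\item[(i)] Let $q_1=0$. Then $\phi_kP_\sigma=0$ if $\sigma(1)>k$. If $\sigma(1)=k$, then
\[\phi_kP_\sigma=\prod_{j<k}(Y_k\ominus Y_j)\cdot P_{\sigma'}(x_2,x_3,\dots;Y^{(k)}).\]
These are identities of polynomials.
\item[(ii)] Let $q_{N-1}=0$. Then $\psi_kP_\sigma=0$ if $\sigma(N)<k$. If $\sigma(N)=k$, then
\[\psi_kP_\sigma=\prod_{j>k}(Y_j\ominus Y_k)\cdot P_{\sigma'}(x;Y^{(k)}).\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) If $\sigma(1)=N$, then $P_\sigma=\prod_{j<N}(x_1\ominus Y_j)\cdot P_{\sigma'}(x_2,\dots;Y^{(N)})$. Indeed, this holds for $w_0$ by (P2), and it propagates by (P3) with $i\le N-2$. This proves the claim for $\sigma(1)=N$.

We continue by downward induction on $c=\sigma(1)$. Put $\tau=s_c\sigma$, so that $\tau(1)=c+1$ and $\tau'=\sigma'$. With $\theta=Y_c\ominus Y_{c+1}$, (P3) gives $\theta P_\sigma=s_cP_\tau-(1+\eps\theta)P_\tau$. For $k\le c$ we have $\phi_kP_\tau=0$, and therefore
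\[
\theta\,\phi_kP_\sigma=s_c\,\phi_{s_c(k)}P_\tau.
\]
The right side vanishes for $k<c$. For $k=c$ it is $\theta$ times the asserted value.

(ii) If $\sigma(N)=1$, then (P2) and (P3) with $i\ge2$ give $P_\sigma=D_{N-1}(\bar Y_1)P_{\sigma'}(x;Y^{(1)})$. Also $\psi_kD_{N-1}(\bar Y_1)=\prod_{j\ne k}(Y_j\ominus Y_1)$, which proves this case. For $c=\sigma(N)>1$, put $\tau=s_{c-1}\sigma$ and $\theta=Y_{c-1}\ominus Y_c$. As before, $\theta\,\psi_kP_\sigma=s_{c-1}\psi_{s_{c-1}(k)}P_\tau$ for $k\ge c$, and upward induction on $c$ applies.
\end{proof}

\begin{cor}\label{cor:delete}
Let $F\in H_N(Y)/(q_1)$. Suppose that $\phi_kF=0$ for $k<c$ and that $\phi_cF=\prod_{j<c}(Y_c\ominus Y_j)\cdot F'$. Then $F_\sigma=F'_{\sigma'}$ whenever $\sigma(1)=c$.

Similarly, let $F\in H_N(Y)/(q_{N-1})$. If $\psi_kF=0$ for $k>c$ and $\psi_cF=\prod_{j>c}(Y_j\ominus Y_c)\cdot F'$, then $F_\sigma=F'_{\sigma'}$ whenever $\sigma(N)=c$.
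\end{cor}

\begin{proof}
Let $k$ be the least value of $\sigma(1)$ with $F_\sigma\ne0$. Lemmas~\ref{lem:basis} and~\ref{lem:delete} show that $\phi_kF\ne0$, so $k\ge c$. Now apply $\phi_c$ to the expansion of $F$ and cancel the product. The second statement is proved in the same way.
\end{proof}

\subsection{The two-sided lift}
Fix the data of Theorem~\ref{thm:main}, and put $N=n+m+r+|\alpha|$.

\begin{defn}\label{def:lift}
Divide $[N]$ into consecutive intervals $A_1,\dots,A_m,B_1,\dots,B_n$ with $|A_j|=\beta_j+1$ and $|B_i|=\alpha_i+1$. Put $a_j=\max A_j$ for $j\le m$ and $a_j=r+j$ for $m<j\le n$. Let $\mathbf c^-$ be the increasing list of the $r$ elements of $[m+r]$ other than the $\max A_j$. Let $\mathbf c^+$ be the increasing list of those other than the $\min A_j$. The \emph{two-sided lift} is
\begin{align*}
\tu&=\langle \mathbf c^-,\ a_{u(1)},\dots,a_{u(n)}\rangle,\\
\tv&=\langle 1,\dots,r,\ \min B_{v(1)},\dots,\min B_{v(n)}\rangle,\\
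\tw&=\langle \mathbf c^+,\ \max B_{w(1)},\dots,\max B_{w(n)}\rangle.
\end{align*}
We also put $w^\circ=\langle\mathbf c^-,\ \min B_{w(1)},\dots,\min B_{w(n)}\rangle$.
\end{defn}

For $m=0$ this is Hwang's block lift.

\begin{exam}\label{ex:lift}
Take $u=435126$, $v=142635$, and $w=164325$, as in \cite{Hw26}. Let $m=2$, $\beta=(1,1)$, and $\alpha=(2,0,0,0,0,0)$. The blocks are $\{1,2\}$, $\{3,4\}$, $\{5,6,7\}$, and the singletons $8,\dots,12$. We get
\begin{align*}
\tu&=1\;3\mid 6\;5\;7\;2\;4\;8\mid 9\;10\;11\;12,\\
\tv&=1\;2\mid 5\;10\;8\;12\;9\;11\mid 3\;4\;6\;7,\\
\tw&=2\;4\mid 7\;12\;10\;9\;8\;11\mid 1\;3\;5\;6,
\end{align*}
of lengths $8$, $26$, and $34$.
\end{exam}

Set $q_i=0$ unless $r<i<r+n$. Put $Y'=(Y_1,\dots,Y_{m+r},y_{m+1},\dots,y_n,0,\dots,0)$ and
\begin{equation}\label{eq:F}
F=P_{\tu}(x;Y')\,P_{\tv}(x;Y)\in H_N(Y).
\end{equation}

\begin{prop}\label{prop:base}
The coefficient $F_{w^\circ}$ is obtained from $\sum_dq^dC^{w,d}_{u,v}(y,t)$ by substituting $Y_{\max A_j}$ for $y_j$ \textup($j\le m$\textup), $Y_{\min B_i}$ for $t_i$, and $q_{r+i}$ for $q_i$.
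\end{prop}

\begin{proof}
We first delete the $r$ initial entries. Suppose that $r>0$, and let $c=\tu(1)=w^\circ(1)$. Since $c\le m+r$, the alphabets $Y$ and $Y'$ agree up to position $c$. By Lemma~\ref{lem:delete}(i), $\phi_kP_{\tu}(x;Y')=0$ for $k<c$, and
\[
\phi_cP_{\tu}(x;Y')=\prod_{j<c}(Y_c\ominus Y_j)\cdot P_{\tu'}(x_2,\dots;Y'^{(c)}).
\]
The values $1,\dots,m+r$ increase in $\tv$, so $P_{\tv}(x;Y)$ is symmetric in $Y_1,\dots,Y_{m+r}$ by (P3). We may therefore move $Y_c$ to the front of $Y$ and apply Lemma~\ref{lem:delete}(i) with $k=1$. This gives $\phi_cP_{\tv}(x;Y)=P_{\tv'}(x_2,\dots;Y^{(c)})$. By Corollary~\ref{cor:delete}, the coefficient $F_{w^\circ}$ is unchanged if we delete the first entries of $\tu,\tv,w^\circ$ and omit $Y_c$ from both alphabets. The properties just used persist, so we can do this $r$ times.

At that point $\tu$ has become $u$ followed by fixed points. By (P1), the first factor is $P_u(x_{r+1},x_{r+2},\dots;y)$, with $y$ and $q$ substituted as in the statement. It does not involve $x_i$ for $i>r+n$. The permutations that remain from $\tv$ and $w^\circ$ agree after their first $n$ entries. Lemma~\ref{lem:delete}(ii), applied to the second factor, and Corollary~\ref{cor:delete} allow us to delete these common entries one at a time from the right. The letters of the first factor are treated as scalars here. We are left with the permutations $v,w$ and the alphabet $(Y_{\min B_1},\dots,Y_{\min B_n})$, as claimed.
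\end{proof}

\section{Proof of Theorem~\ref{thm:main} and consequences}\label{sec:main}

\subsection{Proof of Theorem~\ref{thm:main}}
The element $F$ of \eqref{eq:F} is fixed by $s_i$ whenever $i$ and $i+1$ lie in one block. Indeed, $i$ precedes $i+1$ in $\tv$. If the block is an $A_j$, the same holds in $\tu$. If it is a $B_j$, then $Y'$ involves neither $Y_i$ nor $Y_{i+1}$.

Start from $w^\circ$. For each block $B_i=\{p,\dots,p+k\}$, multiply on the left by $s_p,s_{p+1},\dots,s_{p+k-1}$ in turn. This raises the entry $\min B_i$ to $\max B_i$, and the other values of the block stay in increasing order at the end. For each block $A_j=\{p,\dots,p+k\}$, multiply by $s_{p+k-1},\dots,s_p$ in turn. This raises the values of $A_j$ among the first $r$ entries by one, starting with the largest. Every step increases the length, and the result is $\tw$.

By Lemma~\ref{lem:left}, $F_{\tw}$ is obtained from $F_{w^\circ}$ by applying the corresponding chains of operators $\delta_i$. Chains for different blocks act on disjoint sets of variables. By Proposition~\ref{prop:base}, $F_{w^\circ}$ involves only the first variable of each $B_i$ and the last variable of each $A_j$. Lemma~\ref{lem:chain} now gives
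\[
F_{\tw}\big|_{Y=0}=\sum_dq^{\widetilde d}\;[t^\alpha\bar y^\beta]\,C^{w,d}_{u,v}(y,t).
\]
At $Y=0$ the alphabet $Y'$ becomes $\widetilde y$, so the left side is $\sum_dq^{\widetilde d}C^{\tw,\widetilde d}_{\tu,\tv}(\widetilde y,0)$. This proves \eqref{eq:main}. \qed

\subsection{Consequences}

\begin{cor}\label{cor:answer}
Let $\alpha,\beta\in\NN^n$, and choose $m\le n$ with $\beta_j=0$ for $j>m$. Then
\[
(-1)^{|\beta|}\,[x^\alpha y^\beta]\,\partial_{w/v}\SSch_u(x;y)=c^{\tw}_{\tu,\tv}.
\]
\end{cor}

\begin{proof}
In \eqref{eq:main}, set $\eps=0$, $d=0$, and $y_j=0$ for $j>m$. Then $\bar y_j=-y_j$, and \eqref{eq:skew} applies.
\end{proof}

\begin{exam}
For $u,v,w$ as in Example~\ref{ex:lift}, Hwang computes
\[
\partial_{w/v}\SSch_u(x;y)=(x_1-y_1)(x_1-y_2)(x_1-y_3)(x_4+x_6-y_1-y_2).
\]
The coefficient of $x_1^2y_1y_2$ is $2$. Thus $c^{\tw}_{\tu,\tv}=2$ for the three permutations in $S_{12}$ found there.
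\end{exam}

\subsection{Other Lie types}

\begin{proof}[Proof of Theorem~\ref{thm:km}]
For $\gamma$ in the root lattice, put $\theta(\gamma)=\gamma$ and $\eps=0$ in cohomology. Put $\theta(\gamma)=1-e^{-\gamma}$ and $\eps=-1$ in $K$-theory. Restriction to fixed points identifies the Schubert classes with functions $\xi^u$ on the Weyl group, multiplied pointwise. We use the following facts \cite{KK86,Knu03,LSS10}. The value $\xi^u(\sigma)$ vanishes unless $u\le\sigma$, we have $\xi^u(u)\ne0$, and $\xi^{\mathrm{id}}=1$. The action $(s_if)(\sigma)=s_i(f(s_i\sigma))$ satisfies (P3) with $\theta=\theta(-\gamma_i)$.

These facts determine $\xi^u(\sigma)$ by induction on $\ell(\sigma)$. Hence, for elements of the Weyl group of $G$, the values $\xi^u(\sigma)$ are the same for $G$ and $G_a$, and so are the constants $p^w_{u,v}$.

In $G_a$, every new reflection fixes $F=\xi^u\xi^v$, and every letter of $z_a$ increases the length when $z_aw$ is built from $w$. Put
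\[
Y_{i,k}=\theta(\gamma_i+\gamma_{i,1}+\dots+\gamma_{i,k})\qquad(0\le k\le a_i).
\]
The reflection $s_{i,k}$ exchanges $Y_{i,k-1}$ and $Y_{i,k}$ and fixes the other variables. Moreover, $\theta(\gamma_{i,k})=Y_{i,k}\ominus Y_{i,k-1}$. The proof of Lemma~\ref{lem:left} therefore shows that $p^{z_aw}_{u,v}$ is obtained from $p^w_{u,v}$ by one chain of operators $\delta$ for each $i$. Since $p^w_{u,v}$ involves only the variables $Y_{i,0}=\theta_i$, Lemma~\ref{lem:chain}(i) completes the proof.
\end{proof}

For example, the coefficient of $\gamma_3$ in an equivariant structure constant of $SL_8/B$ is an ordinary structure constant of type $E_8$.

\section{Positivity of a direct image}\label{sec:direct}

All varieties are complex, and SNC stands for simple normal crossing. Let $T$ be a torus with character lattice $\mathsf X$, acting on $\Aff^N$ so that the coordinate functions $z_k$ have nonzero weights $\chi_k$. We identify $K_T(\Aff^N)$ with $R(T)$, so that the hyperplane $z_k=0$ has class $1-e^{\chi_k}$. Fix a rational polyhedral cone $\mathsf C\subseteq\mathsf X_{\mathbb R}$ containing the $\chi_k$. An element of $R(T)$ is \emph{$\kappa$-positive} if it is a possibly empty sum of terms
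\[
(-1)^{|I|-\kappa}\,e^\lambda\prod_{k\in I}(1-e^{\chi_k}),\qquad I\subseteq[N],\quad |I|\ge\kappa,\quad\lambda\in\mathsf C\cap\mathsf X.
\]

\begin{thm}\label{thm:direct}
Let $Z$ be a smooth $T$-variety of pure dimension, let $\pi\colon Z\to\Aff^N$ be projective and equivariant, and let $\partial\subset Z$ be an invariant reduced SNC divisor. Suppose that $Z^\circ=Z\setminus\partial$ has a proper equivariant morphism to a representation of $T$ that is generically finite on every component.
\begin{enumerate}
\item[(i)] The class $[R\pi_*\cO_Z(-\partial)]$ is $(N-\dim Z)$-positive.
\item[(ii)] Let $N=0$. Suppose that a one-parameter subgroup of $T$ acts nontrivially on every component of $Z$, and that every point of $Z^\circ$ has its limit at $0$ in $Z^\circ$. Then this class is zero.
\end{enumerate}
\end{thm}

The use of a vanishing theorem to fix the sign follows Brion \cite{Bri02} and Anderson, Griffeth, and Miller \cite{AGM11}; see also \cite{And23}. Treating one weight at a time by means of a family over $\PP^1$ follows \cite{Gra01,GX25}. The new point is the treatment of the special fibre, which we filter by the jumps of a rounded $\QQ$-divisor.

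\subsection{Rounded ample divisors}
Write $\mathsf C$ as the set where finitely many integral linear forms are $\ge0$, and let $\mathsf U$ be the set where they are all $>-1$. Then $\mathsf U$ is a convex open neighbourhood of $0$, with
\[
\mathsf U+\mathsf C\subseteq\mathsf U\qquad\text{and}\qquad\mathsf U\cap\mathsf X=\mathsf C\cap\mathsf X.
\]
An invariant divisor carries its natural linearization. For an equivariant $\QQ$-line bundle $H$, we write $\wt_pH$ for the weight of its fibre at a fixed point $p$.

\begin{prop}\label{prop:round}
Let $Z$ be a smooth irreducible projective $T$-variety with an invariant SNC divisor $S=\sum S_j$. Let $f=(f_1,\dots,f_N)\colon Z\to(\PP^1)^N\supset\Aff^N$ be equivariant, and suppose that each $f_k^*(\infty)$ is a possibly zero divisor supported on $S$. Let $\cN$ be an equivariant line bundle and $\Delta$ a $\QQ$-divisor supported on $S$. Suppose that $H=\cN+\Delta$ is ample and that $-\wt_pH\in\mathsf U$ for all fixed points $p$. Put $\cL=\cN(\lceil\Delta\rceil)$. Then the restriction $\xi$ of $[Rf_*\cL^{-1}]$ to $\Aff^N$ is $(N-\dim Z)$-positive.
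\end{prop}

\begin{proof}
We use induction on $N$.

\emph{The case $N=0$.} The bundle $\cL$ is the sum of an ample $\QQ$-divisor and an SNC divisor $\lceil\Delta\rceil-\Delta$ with coefficients in $[0,1)$. By Kawamata--Viehweg vanishing \cite[Theorem~9.1.18]{Laz04}, $\omega_Z\otimes\cL$ has no higher cohomology. By Serre duality,
\begin{equation}\label{eq:KV}
\xi=(-1)^{\dim Z}\,[H^0(Z,\omega_Z\otimes\cL)^*].
\end{equation}
Let $\mu$ be a weight of $H^0(Z,\omega_Z\otimes\cL)$, and let $\nu$ be a generic cocharacter. The open Bia\l ynicki-Birula cell provides a fixed point $p$ whose cotangent weights $\tau_i$ all satisfy $\langle\tau_i,\nu\rangle\ge0$. The conormal lines of the components of $S$ through $p$ are part of a weight basis of the cotangent space. Hence
\[
\wt_p(\omega_Z\otimes\cL)=\wt_pH+\sum_i(1-c_i)\tau_i\qquad\text{with }0\le c_i<1.
\]
Expanding a section of weight $\mu$ at $p$ shows that $\langle\mu,\nu\rangle\ge\langle\wt_pH,\nu\rangle$. Since $\nu$ is an arbitrary generic cocharacter, $\mu$ lies in the convex hull of the weights $\wt_pH$. Thus $-\mu\in\mathsf U\cap\mathsf X\subseteq\mathsf C$, as required.

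\emph{The inductive step.} Put $\kappa=N-\dim Z$, $\chi=\chi_N$, and $F=f_N^*(\infty)$. Consider $[Rf_*\cL^{-1}]$ on $\Aff^{N-1}\times\PP^1$. Let $\xi'$ be its direct image on $\Aff^{N-1}$, and let $\xi_\infty$ be its restriction to $\Aff^{N-1}\times\{\infty\}$. Localization on $\PP^1$ gives $\xi'=\xi/(1-e^\chi)+\xi_\infty/(1-e^{-\chi})$, that is,
\begin{equation}\label{eq:sweep}
\xi=(1-e^\chi)\,\xi'+e^\chi\,\xi_\infty.
\end{equation}
By induction, $\xi'$ is $(\kappa-1)$-positive with all $I\subseteq[N-1]$. So the first summand is $\kappa$-positive.

The class $\xi_\infty$ is the direct image of $\cL^{-1}/\cL^{-1}(-F)$. Decrease the coefficients of $\Delta$ by small generic rational numbers. This changes neither $\cL$ nor the validity of the hypotheses. For $0\le a\le1$, put $\cL_a=\cN(\lceil\Delta+aF\rceil)$. The sheaves $\cL_a^{-1}$ decrease from $\cL^{-1}$ to $\cL^{-1}(-F)$. They jump just after the values $a$ at which a component $S_j$ of $F$ has an integral coefficient $c$ in $\Delta+aF$. By genericity, each such $a$ determines $j$. The quotient at this jump is $\cL_a^{-1}|_{S_j}$.

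If $S_j\subseteq f_k^{-1}(\infty)$ for some $k<N$, this quotient contributes nothing over $\Aff^{N-1}$. Otherwise, equip $S_j$ with the divisor $(S-S_j)|_{S_j}$, the maps $f_1,\dots,f_{N-1}$, and
\[
\cN'=\cN(cS_j)|_{S_j}\otimes e^{-\chi},\qquad \Delta'=(\Delta+aF-cS_j)|_{S_j}.
\]
Rounding commutes with restriction because $S$ is SNC. Therefore $\cN'(\lceil\Delta'\rceil)^{-1}=e^\chi\otimes\cL_a^{-1}|_{S_j}$. The bundle $\cO(F)|_{S_j}$ is trivial of weight $\chi$. It follows that $\cN'+\Delta'$ is ample and that
\[
-\wt_p(\cN'+\Delta')=-\wt_pH+(1-a)\chi\in\mathsf U.
\]
Since $(N-1)-\dim S_j=\kappa$, induction shows that the contribution of this jump to $e^\chi\xi_\infty$ is $\kappa$-positive. Summing over the jumps and using \eqref{eq:sweep} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:direct}}
We may assume that $Z$ is irreducible. Add to $z_1,\dots,z_N$ the coordinates of the given morphism. We obtain weight functions $z_1,\dots,z_{N'}$ on $Z^\circ$ that define a proper, generically finite morphism to $\Aff^{N'}$.

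By equivariant compactification and resolution \cite{Kol07}, there is a smooth projective $T$-variety $\overline Z$ with the following properties. Every $z_k$ extends to a morphism $f_k\colon\overline Z\to\PP^1$. The open set $Z_1$ where $f_1,\dots,f_N$ are finite has an equivariant projective birational morphism $\varphi\colon Z_1\to Z$ over $\Aff^N$.

The divisor $\Theta=\sum_{k\le N'}f_k^*(\infty)$ is nef and big. Since $Z^\circ\to\Aff^{N'}$ is proper, the support of $\Theta$ meets $Z_1$ exactly in $\varphi^{-1}(\partial)$. Kodaira's lemma, applied with a weight vector, gives an invariant effective $\QQ$-divisor $E$ such that $\Theta-E$ is ample. Blow up further and add a small exceptional divisor to $E$. We may then assume that $\Theta$, $E$, and the exceptional locus of $\varphi$ lie in an invariant SNC divisor $S$.

For $0<c\ll1$, the multiplier ideal of $(1-c)\partial$ is trivial. Local vanishing \cite[Theorem~9.4.1]{Laz04} thus gives $R\varphi_*\omega_{Z_1}(\Theta_{\mathrm{red}})=\omega_Z(\partial)$. By duality,
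\[
R\varphi_*\cO_{Z_1}(-\Theta_{\mathrm{red}})=\cO_Z(-\partial).
\]
For small positive rationals $c_1,c_2$, the divisor $\Delta=c_1(\Theta-c_2E)$ is ample and $\lceil\Delta\rceil=\Theta_{\mathrm{red}}$. Its weights at the fixed points are small, so their negatives lie in $\mathsf U$. Proposition~\ref{prop:round} with $\cN=\cO$ proves (i).

For (ii), take $\mathsf C=0$. By \eqref{eq:KV} and the argument following it, we must show that $H^0(\overline Z,\omega(\Theta_{\mathrm{red}}))$ vanishes, and we know that $T$ acts trivially on this space. Let $p$ be the limit of a general point of $\overline Z$ under the one-parameter subgroup. By hypothesis, $p\notin\Theta$. The weights of the subgroup on the cotangent space at $p$ are weakly of one sign and not all zero. Hence no nonzero invariant top form is regular at $p$. \qed

\section{Proof of Theorem~\ref{thm:pos} and consequences}\label{sec:laumon}

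We express $C^{w,d}_{u,v}(y,t)$ as a direct image to which Theorem~\ref{thm:direct} applies. Computing quantum products by degeneracy loci on Quot schemes goes back to Bertram \cite{Ber97} and Ciocan-Fontanine \cite{CF99}. The loci below are those of Fulton's universal Schubert polynomials \cite{Ful99}. For quantum $K$-theory, related models appear in the work of Kato \cite{Kat18} and of Sinha and Zhang \cite{SZ24}. We prove the comparison that we need.

In this section $\eps=-1$. Let $V$ and $V'$ be two copies of $\CC^n$, and let $T$ be the product of their diagonal tori, with weights $\tau_i$ on $V$ and $\tau'_j$ on $V'$. We put $1-t_i=e^{\tau_i}$ and $1-y_j=e^{\tau'_j}$, so that $\Lambda=R(T)$. The coordinate functions on $M=\Hom(V,V')$ have weights $\tau_i-\tau'_j$, and
\begin{equation}\label{eq:weights}
1-e^{\tau_i-\tau'_j}=t_i\ominus y_j.
\end{equation}
Let $B^+$ and $B^-$ be the groups of invertible upper and lower triangular matrices. Their orbits in $\mathrm{Fl}_n$ are the cells $X_w$ of dimension $\ell(w)$ and $X^v$ of codimension $\ell(v)$, respectively.

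\subsection{Laumon spaces}
Put $E_k=\CC^k$ for $k<n$ and $E_n=V$. Let
\[
\cR=\bigoplus_{k<n}\Hom(E_k,E_{k+1}),\qquad \Gamma=\prod_{k<n}GL(E_k),\qquad G=GL(V).
\]
The set $\cR^\circ$ where all maps are injective has complement of codimension two, and $\cR^\circ/\Gamma=\mathrm{Fl}_n$.

The Laumon space, or hyperquot scheme, $\cQ_d$ is the projective scheme of flags of subsheaves $\cE_1\subset\dots\subset\cE_n=V\otimes\cO_{\PP^1}$, where $\cE_k$ has rank $k$ and degree $-d_k$ \cite{CF99}. Equivalently, it parametrizes maps of degree $d$ from $\PP^1$ to the stack $[\cR/\Gamma]$ that land generically in $\mathrm{Fl}_n$. We write $\rho_p$ for evaluation at $p\in\PP^1$.

\begin{lem}\label{lem:smooth}
The scheme $\cQ_d$ is smooth of dimension $\binom n2+2|d|$. For distinct points $p_1,\dots,p_s$, evaluation gives a smooth morphism
\[
\cQ_d\longrightarrow[\cR/\Gamma\times B^+]\times[\cR/\Gamma\times B^-]\times[\cR/\Gamma\times G]^{s-2}.
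\]
\end{lem}

\begin{proof}
At a point $\cE_\bullet$, the infinitesimal action of $\Gamma$ gives an injective map of sheaves
\[
\bigoplus_{k<n}\mathcal End(\cE_k)\longrightarrow\bigoplus_{k<n}\mathcal Hom(\cE_k,\cE_{k+1}).
\]
Its cokernel $\cT$ has rank $\binom n2$ and degree $2|d|$. The tangent space of $\cQ_d$ is $H^0(\cT)$, and the obstructions lie in $H^1(\cT)$.

Since $G$ is transitive on $\mathrm{Fl}_n$, the map $\mathfrak g\otimes\cO\to\cT$ has a torsion cokernel $\mathcal C$. Its image is globally generated, so it has no $H^1$. Therefore $H^1(\cT)=0$, and $H^0(\cT)$ surjects onto $H^0(\mathcal C)$ and onto $\bigoplus_i\mathcal C|_{p_i}$. The fibre $\mathcal C|_p$ is the normal space to the $\Gamma\times G$-orbit of $\rho_p$. This proves the lemma with $G$ in all factors. Finally, $H^0(\cT)$ contains the vectors given by the diagonal action of $\mathfrak g$, and $\mathfrak g\oplus\mathfrak g$ is spanned by the diagonal and $\mathfrak b^+\oplus\mathfrak b^-$. So the first two copies of $G$ can be replaced by $B^+$ and $B^-$.
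\end{proof}

\subsection{The quantum relations}
Let $\mathsf R=R(\Gamma\times T)$. Substituting the bundles $\cE_k|_p$ for the $E_k$ gives a homomorphism $\mathsf R\to K_T(\cQ_d)$, which is independent of $p\in\PP^1$. Put
\[
\langle f\rangle=\sum_dq^d\,\chi(\cQ_d,f)\in\Lambda[[q]],
\]
and extend this linearly to $\mathsf R[[q]]$. Let $\cJ$ be the ideal of all $g$ such that $\langle fg\rangle=0$ for every $f$. Put
\[
\Pi_k(z)=\sum_l(-1)^l\,[\wedge^lE_k]\,z^{k-l},\qquad L_k=\det E_k/\det E_{k-1}.
\]
The next lemma is a form of the quantum Whitney relations; compare \cite{GMS23}.

\begin{lem}\label{lem:relation}
For $1\le k<n$, we have $\Pi_{k+1}\equiv(z-L_{k+1})\Pi_k+q_kL_{k+1}z\,\Pi_{k-1}$ modulo $\cJ$.
\end{lem}

\begin{proof}
Fix $p\in\PP^1$, and let $d'$ be $d$ with $d_k$ lowered by one. Let $\mathfrak E$ parametrize pairs $(\cE_\bullet,\cE'_\bullet)\in\cQ_d\times\cQ_{d'}$ that differ only in the $k$th term, where $\cE_k\subset\cE'_k$ and the quotient $\cL=\cE'_k/\cE_k$ is a line supported at $p$. For $d_k=0$, both $\mathfrak E$ and $\cQ_{d'}$ are empty.

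Over $\cQ_d$, the scheme $\mathfrak E$ is the zero scheme of $\cL\to\cE_{k+1}|_p$ in the bundle of lines $\cL\subset\cE_k|_p$. Over $\cQ_{d'}$, it is the zero scheme of $\cE_{k-1}|_p\to\cL$ in the bundle of quotient lines of $\cE'_k|_p$. The corresponding zero schemes over $\cR$ are smooth of the expected codimension. By Lemma~\ref{lem:smooth}, both sections are regular.

Evaluate $f\in\mathsf R$ at a point other than $p$, so that its two pullbacks to $\mathfrak E$ agree. We compute $\chi(\mathfrak E,f\cL^j)$ in both ways, using the Koszul complex and the localization formula for a projective bundle. With $\xi_1,\dots,\xi_k$ the roots of $\Pi_k$, this gives
\[
\chi\Bigl(\cQ_d,\ f\sum_a\frac{\xi_a^{j-1}\,\Pi_{k+1}(\xi_a)}{L_{k+1}\,\Pi_k'(\xi_a)}\Bigr)
=\chi\Bigl(\cQ_{d'},\ f\sum_a\frac{\xi_a^{j}\,\Pi_{k-1}(\xi_a)}{\Pi_k'(\xi_a)}\Bigr).
\]
The difference of the two sides of the asserted congruence has degree at most $k$ in $z$ and zero constant term. Write it as $z\,g(z)$. The display says that $\sum_a\xi_a^jg(\xi_a)/\Pi_k'(\xi_a)\in\cJ$ for all $j\ge0$. Since $\sum_a\xi_a^i/\Pi_k'(\xi_a)=h_{i-k+1}(\xi)$, these sums for $j=0,\dots,k-1$ are unitriangular combinations of the coefficients of $g$. Hence the coefficients of $g$ lie in $\cJ$.
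\end{proof}

Let $\GG_u(y)\in\mathsf R$ be obtained from $\mathfrak G_u(x;y)$ by replacing the factor $e_l(x_1,\dots,x_k)$ of each standard product by $e_l(1-\xi_1,\dots,1-\xi_k)$, where the $\xi_a$ are the roots of $\Pi_k$. These classes satisfy (P3), and
\[
\GG_{w_0}(y)=\prod_{k<n}\lambda_{-1}\bigl(E_k\otimes e^{-\tau'_{n-k}}\bigr),\qquad\text{where }\lambda_{-1}=\sum_l(-1)^l\wedge^l.
\]
Substitute $z=(1-b)^{-1}$ in Lemma~\ref{lem:relation} and compare with \eqref{eq:D}. We see that $x_k\mapsto1-L_k$ sends $D_k(b)$ to $z^{-k}\Pi_k(z)$ modulo $\cJ$. As $E_n=V$, this defines a homomorphism $H_n(t)\to\mathsf R[[q]]/\cJ$, which sends $P_u(x;y)$ to $\GG_u(y)$. Therefore
\begin{equation}\label{eq:modJ}
\GG_u(y)\,\GG_v(t)\equiv\sum_{w,d}q^d\,C^{w,d}_{u,v}(y,t)\,\GG_w(t)\pmod{\cJ}.
\end{equation}

\subsection{Three Schubert conditions}

\begin{lem}\label{lem:omega}
There is a smooth irreducible variety $\Omega_u$ with a projective morphism to $\cR\times M$, equivariant for $\Gamma\times G\times B^-$ with $B^-$ acting on $V'$, such that the following hold. It maps birationally onto the closure of the set of pairs $(\rho,g)$ with $\rho\in\cR^\circ$, $g$ invertible, and $g\rho\in X^u$. The derived direct image of its structure sheaf has class $\GG_u(y)$.
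\end{lem}

\begin{proof}
Let $\Omega_{w_0}$ parametrize $(\rho,g)$ together with complete flags in $E_1,\dots,E_n$, such that every map in $E_1\to\dots\to E_n\to V'$ sends the $a$-dimensional subspace into the $a$-dimensional subspace. Here $V'$ carries the flag fixed by $B^-$. This is a vector bundle over a product of flag varieties. At a general point all maps are injective and the flags are determined, which gives birationality.

Let $\xi^{(k)}_a$ be the successive quotients of the flag in $E_k$, and put $\xi'_b=e^{\tau'_{n+1-b}}$. The Koszul class of $\Omega_{w_0}$ is
\[
\prod_{a<b\le n}(1-\xi^{(n)}_a/\xi'_b)\cdot\prod_{k<n}K_k,\qquad K_k=\prod_{a<b\le k+1}(1-\xi^{(k)}_a/\xi^{(k+1)}_b).
\]
Let $h$ be a polynomial of degree at most $k+1-a$ in its $a$th variable. The direct image of $K_k\,h(\xi^{(k+1)})$ along the flag variety of $E_{k+1}$ is $h(\xi^{(k)})$. Indeed, both are polynomials in $\xi^{(k)}$ with these degree bounds. By localization they agree whenever the $\xi^{(k)}_a$ are set equal to distinct roots of $\Pi_{k+1}$, and these values determine such a polynomial. We apply this for $k=n-1,\dots,1$. After each step we split off the symmetric factor $\prod_{a\le k}(1-\xi^{(k)}_a/\xi'_{k+1})$. The result is $\GG_{w_0}(y)$.

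If $s_iu<u$, put $\Omega_{s_iu}=P\times^{B^-}\Omega_u$, where $P\supset B^-$ is the minimal parabolic subgroup for $s_i$. Birationality follows as for Bott--Samelson varieties. With $\theta=y_i\ominus y_{i+1}$, localization on $P/B^-$ shows that the new class is $\bigl(s_i\GG_u-(1-\theta)\GG_u\bigr)/\theta$. This is $\GG_{s_iu}$ by (P3).
\end{proof}

Over the invertible maps $g$, the variety $\Omega_v$ is a product of $G$ and its fibre $\Omega'_v$ over the identity. So $\Omega'_v\to\cR$ is a $\Gamma\times B^-$-equivariant resolution of the closure of the preimage of $X^v$, with class $\GG_v(t)$.

For the third condition, let $O_w\subset\cR^\circ$ be the preimage of $X_w$. Choose a projective $\Gamma\times B^+$-equivariant resolution $\Sigma_w$ of its closure in $\cR$ that is an isomorphism over $O_w$ and has SNC boundary $\partial_w$. Let $\Xi_w\in\mathsf R$ be the class of the derived direct image of $\cO(-\partial_w)$ on $\cR$.

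Let $Z\to\cQ_d\times M$ be the fibre product of the pullbacks of $\Sigma_w$ along $\rho_0$, of $\Omega'_v$ along $\rho_\infty$, and of $\Omega_u$ along $(\rho_1,g)$. Let $Z'\to\cQ_d$ be defined by the first two conditions alone. In both cases, let $\partial$ be the preimage of $\partial_w$.

\begin{lem}\label{lem:Z}
The morphisms $\pi\colon Z\to M$ and $Z'\to\mathrm{pt}$ satisfy the hypotheses of Theorem~\ref{thm:direct}. We have $\dim M-\dim Z=\kappa$ and
\[
[R\pi_*\cO_Z(-\partial)]=\chi\bigl(\cQ_d,\GG_u(y)\GG_v(t)\Xi_w\bigr),\qquad
\chi(Z',\cO(-\partial))=\chi\bigl(\cQ_d,\GG_v(t)\Xi_w\bigr).
\]
A general point of any component of $Z$ or $Z'$ gives a flag of subbundles.
\end{lem}

\begin{proof}
We treat $Z$; the same proof applies to $Z'$. By Lemma~\ref{lem:smooth} and base change, the morphism
\[
\cQ_d\times M\to[\cR/\Gamma\times B^+]\times[\cR/\Gamma\times B^-]\times[(\cR\times M)/\Gamma\times G]
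\]
is smooth. So $Z$ is smooth of the stated dimension, $\partial$ is SNC, and flat base change gives the class. Moreover, a general point of each component lies over the open sets where the three resolutions are isomorphisms and where $\rho_0,\rho_\infty,\rho_1\in\cR^\circ$.

For any fourth point $p$, Lemma~\ref{lem:smooth} shows that $\rho_p\notin\cR^\circ$ only in codimension at least two on $Z$. The union of these loci over all such $p$ has codimension at least one. Hence a general point of each component gives a flag of subbundles.

The maps $\wedge^k\cE_k\to\wedge^kV\otimes\cO$ define the Pl\"ucker morphism
\[
\cQ_d\to\prod_{k<n}\PP\bigl(\wedge^kV\otimes H^0(\cO(d_k))\bigr),
\]
which is injective on flags of subbundles. Let $\mathbb U$ be the affine chart where, for every $k$, the Pl\"ucker coordinate indexed by $\{w(1),\dots,w(k)\}$ is nonzero at $0\in\PP^1$. A point in the closure of $O_w$ lies in $O_w$ exactly when these coordinates are nonzero. Thus $Z\setminus\partial$ is the preimage of $\mathbb U$. The morphism $Z\setminus\partial\to\mathbb U\times M$ is therefore proper, and it is generically injective on each component.
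\end{proof}

\begin{lem}\label{lem:dual}
We have $\langle\GG_v(t)\,\Xi_w\rangle=1$ if $v=w$, and $\langle\GG_v(t)\,\Xi_w\rangle=0$ otherwise.
\end{lem}

\begin{proof}
Let $d\ne0$. Rotation of $\PP^1$, fixing $0$ and $\infty$, acts on $(Z',\partial)$ and commutes with $T$. In one of its two directions, every point of $\mathbb U$ has a limit in $\mathbb U$. By properness, the same holds in $Z'\setminus\partial$. The action is nontrivial on every component, because a general point is a nonconstant map $\PP^1\to\mathrm{Fl}_n$. Theorem~\ref{thm:direct}(ii) for the torus $T\times\CC^*$ gives $\chi(Z',\cO(-\partial))=0$.

Let $d=0$. Then $Z'\setminus\partial\to X_w$ is proper and generically injective, and $\dim Z'=\ell(w)-\ell(v)$. A one-parameter subgroup of $T$ contracts $X_w$ to a point. If $\ell(w)>\ell(v)$, Theorem~\ref{thm:direct}(ii) applies again. Otherwise $Z'=X_w\cap X^v$, which is a point for $v=w$ and is empty for $v\ne w$.
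\end{proof}

\subsection{Proof of Theorem~\ref{thm:pos}}
Multiply \eqref{eq:modJ} by $\Xi_w$ and apply $\langle\,\cdot\,\rangle$. By Lemmas~\ref{lem:Z} and~\ref{lem:dual},
\[
C^{w,d}_{u,v}(y,t)\big|_{\eps=-1}=[R\pi_*\cO_Z(-\partial)].
\]
Theorem~\ref{thm:direct}(i) shows that this class is $\kappa$-positive for the cone $\mathsf C$ spanned by the $\tau_i-\tau'_j$.

A lattice point $\lambda\in\mathsf C$ has the form $\sum a_i\tau_i-\sum b_j\tau'_j$, with $a_i,b_j\in\NN$ and $\sum a_i=\sum b_j$. So $\lambda$ is a sum of weights $\tau_i-\tau'_j$. By \eqref{eq:weights}, $e^\lambda$ is then a product of factors $1-z_{ij}$. This gives the expansion \eqref{eq:terms} at $\eps=-1$. Both $C^{w,d}_{u,v}$ and the terms \eqref{eq:terms} are homogeneous of degree $\kappa$, and such an element is determined by its value at $\eps=-1$. The first assertion follows.

For the second, identify $V'$ with $V$, and let $M^+\subset M$ be the affine space of unipotent upper triangular matrices. The pair $(Z,\partial)$ and the morphism $\pi$ are $B^-$-equivariant, and multiplication $B^-\times M^+\to M$ is an open immersion. Over its image, $Z$ is the product of $B^-$ and $\pi^{-1}(M^+)$. Hence $\pi^{-1}(M^+)\to M^+$ satisfies the hypotheses of Theorem~\ref{thm:direct} for the subtorus $\tau=\tau'$, with the same $\kappa$. Its class is $C^{w,d}_{u,v}(t,t)$ at $\eps=-1$. The coordinates on $M^+$ have the weights $\tau_i-\tau_j$ with $i>j$, and every lattice point in their cone is a sum of these weights. We conclude as before. \qed

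\subsection{Consequences}
Theorem~\ref{thm:pos} proves Conjecture~\ref{conj:pos}. Setting $y=t=0$ and using Remark~\ref{rmk:QK} gives the first statement below. The second follows because $z_{ij}=t_i+\bar y_j+\eps t_i\bar y_j$.

\begin{cor}
The quantum $K$-theory structure constants $N^{w,d}_{u,v}$ of $\mathrm{Fl}_n$ satisfy
\[
(-1)^{\ell(w)-\ell(u)-\ell(v)}N^{w,d}_{u,v}\ge0.
\]
Moreover, $C^{w,d}_{u,v}(y,t)$ is a polynomial in $\eps$, the $t_i$, and the $\bar y_j$ with nonnegative integer coefficients.
\end{cor}

By Theorem~\ref{thm:main}, each of these coefficients is, up to the sign above, one of the numbers $N^{\tw,\widetilde d}_{\tu,\tv}$. The differences $z_{ij}$ are algebraically dependent, so the expansion \eqref{eq:terms} is not unique, and ours depends on choices of resolutions. We leave the following open.

\begin{ques}
Can the expansion \eqref{eq:terms} be chosen so that each multiplicity is, up to sign, a single ordinary structure constant with explicit indices? For $G$ of type $A$, does Theorem~\ref{thm:km} have a version in which the larger group also has type $A$?
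\end{ques}

\end{document}
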